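\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\hh}{\mathfrak h}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[RDEs beyond H\"ormander's condition]{Smooth density for rough differential equations \\ beyond H\"ormander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

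\begin{abstract}
We study differential equations driven by a fractional Brownian motion with Hurst parameter $1/4<H\le 1/2$, along smooth vector fields whose Lie brackets need not span. We prove that the solution has a smooth density as soon as the same vector fields have a smoothing heat semigroup, and that this principle fails for every $H>1/2$. More precisely, a logarithmic subelliptic estimate of order $H$ gives global smoothness, and one of order $H+1/2$ gives local smoothness. Both orders are optimal. The proof rests on an energy inequality which takes the place of Norris' lemma.
\end{abstract}

\subjclass[2020]{60L20, 60G22, 35H10}
\keywords{fractional Brownian motion, rough paths, hypoellipticity, infinite degeneracy}

\maketitle

\section{Introduction}

Consider a fractional Brownian motion $B=(B^1,\ldots,B^d)$ with Hurst parameter $H>1/4$. Its components are independent centered Gaussian processes, with $B_0=0$ and $\be|B^j_t-B^j_s|^2=|t-s|^{2H}$. We are interested in the law of the solution to
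\begin{equation}\label{eq:rde}
dy_t=V_0(y_t)\,dt+\sum_{j=1}^d V_j(y_t)\,dB^j_t,\qquad t\in[0,T],\qquad y_0=a .
\end{equation}
The state space $E$ is either $\R^m$ or a compact Riemannian manifold without boundary, and the vector fields are smooth and bounded together with all their derivatives. The equation is understood in the rough path sense, for the canonical lift of $B$. When $H=1/2$ it is a Stratonovich equation.

\smallskip

Under H\"ormander's bracket condition the regularity of this law is well understood. Baudoin and Hairer \cite{BH} obtained a smooth density for $H>1/2$, and Cass and Friz \cite{CF} proved absolute continuity in the rough regime. Hu and Tindel \cite{HT} obtained smoothness for $1/3<H<1/2$ and a class of nilpotent vector fields, and left the general hypoelliptic case as an open problem. The Norris lemma of Hairer and Pillai \cite{HP} and the integrability estimates of Cass, Litterer and Lyons \cite{CLL} then led to the theorem of Cass, Hairer, Litterer and Tindel \cite{CHLT}, which covers all $H>1/4$. The condition on the vector fields in that theorem is the same for all values of $H$.

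\smallskip

For diffusions, however, hypoellipticity is a much wider notion than the bracket condition. Kusuoka and Stroock \cite{KS} found a sharp threshold for the hypoellipticity of certain operators which degenerate to infinite order, and Bell and Mohammed \cite{BM} extended its sufficiency to general degeneracies along a hypersurface. Morimoto \cite{Mo} and Christ \cite{Chr} showed that it is enough to gain slightly more than a logarithm of a derivative. These results use the Markov property or the generator, and both are missing when $H\ne1/2$. To our knowledge, no counterpart is available for equation \eqref{eq:rde}.

\smallskip

Our first result says that in the rough regime no bracket condition is needed: smoothing is inherited from Brownian motion, whatever its cause. Set $L=\frac12\sum_{j=1}^dV_j^2$.

\begin{theorem}\label{thm:comparison}
Assume that $e^{tL}$ maps $L^2(E)$ into $H^1(E)$ for every $t>0$. (For compact $E$, this holds if the diffusion generated by $L$ has smooth transition densities, and it holds if $\partial_t-L$ is hypoelliptic.) Then for every $H\in(1/4,1/2]$, every drift $V_0$ and every $T>0$, the random variable $y_T$ has a density $q_T(a,\cdot)$, and $q_T\in C^\infty(E\times E)$.
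\end{theorem}

Rough noise in fact smooths strictly more than Brownian noise. To quantify this, write $\|\cdot\|$ for the norm of the complex space $L^2(E)$, and set $\jD=(1-\Delta)^{1/2}$ and $\|u\|_s=\|\jD^su\|$. The possible obstructions to smoothness are approximate joint eigenfunctions of $V_1,\ldots,V_d$ which live at high frequency.

\begin{definition}\label{def:quasi}
Let $\alpha\ge\beta>0$ and let $O\subset E$ be open. An $(\alpha,\beta)$-quasimode in $O$ is a sequence $(u_n,\mu_n)\in C_c^\infty(O)\times\R^d$ such that $\|u_n\|=1$, $\ell_n:=-\log\|u_n\|_{-1}\to\infty$, and
\[
|\mu_n|=O(\ell_n^\alpha),\qquad \|(V_j-i\mu_{n,j})u_n\|=O(\ell_n^\beta),\quad 1\le j\le d .
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $1/4<H\le1/2$, and let $V_0$ and $T>0$ be arbitrary.

\noindent\emph{(i)} If $E$ carries no $(1/2,H)$-quasimode, then $y_T$ has a density $q_T(a,\cdot)$, and $q_T\in C^\infty(E\times E)$.

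\noindent\emph{(ii)} If an open set $O$ carries no $(1,H+1/2)$-quasimode, then the law of $y_T$ has a smooth density in $O$. If moreover $a\in O$, it has a smooth density on all of $E$.
\end{theorem}

These hypotheses are logarithmic subelliptic estimates. Indeed, suppose that for every $\delta>0$ we have
\begin{equation}\label{eq:log}
\|(\log\jD)^\beta u\|^2\le\delta\sum_{j=1}^d\|V_ju\|^2+C_\delta\|u\|^2,\qquad u\in C_c^\infty(O).
\end{equation}
Then $O$ carries no $(\beta,\beta)$-quasimode, because the frequencies $\jD\le e^{\ell_n/2}$ carry a mass at most $e^{-\ell_n}$ of $u_n$. The case $\beta=1$ is the condition of Morimoto and Christ, and it implies the hypothesis of (ii) for all $H\le1/2$. When $V_1,\ldots,V_d$ are pointwise linearly independent and $E$ is compact, it is enough to have \eqref{eq:log} with $\beta=H$ in (i) and with $\beta=H+1/2$ in (ii); see Proposition~\ref{prop:indep}.

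\smallskip

Here is a geometric consequence. For a word $w$ in the letters $1,\ldots,d$, denote by $V_{[w]}$ the corresponding iterated bracket, and set
\[
\hh_r(y)=\min_{|\eta|=1}\sum_{|w|\le r}\langle\eta,V_{[w]}(y)\rangle^2 .
\]
We call a point $y_*$ \emph{$\beta$-admissible} if one of the following holds for some $r$. Either $\hh_r(y_*)>0$, or there is a smooth function $\vp$ with $\vp(y_*)=0$ and $V_j\vp(y_*)\ne0$ for some $j\ge1$, such that in a fixed neighborhood of $y_*$
\[
\hh_r\ge c_\delta\exp\big(-\delta|\vp|^{-1/\beta}\big)\quad\text{for every }\delta>0,\text{ with }c_\delta>0 .
\]

\begin{corollary}\label{cor:flat}
Let $1/4<H\le1/2$. If $E$ is compact and all its points are $H$-admissible, then $q_T\in C^\infty(E\times E)$. If $y_*$ is $(H+1/2)$-admissible, then $y_T$ has a smooth density near $y_*$, and on all of $E$ when $a=y_*$.
\end{corollary}

Thus the brackets may degenerate like $\exp(-|\vp|^{-\nu})$, with $\nu<1/H$ in the global statement and $\nu<2/(1+2H)$ in the local one. At $H=1/2$ the second bound is the threshold $\nu<1$ of \cite{KS,BM}. The dependence on $H$ is real, and so is the restriction $H\le1/2$.

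\begin{theorem}\label{thm:sharp}
\emph{(i)} For each $H\in(1/4,1/2]$, the exponents $H$ and $H+1/2$ in Theorem~\ref{thm:main} and Corollary~\ref{cor:flat} cannot be replaced by smaller numbers, even for pointwise linearly independent vector fields on a torus.

\noindent\emph{(ii)} For each $H\in(1/2,1)$ and $T>0$, there are smooth vector fields on a torus which satisfy the assumption of Theorem~\ref{thm:comparison} and carry no quasimode of any order, but for which the law of $y_T$ is not absolutely continuous for some starting point.
\end{theorem}

Two limitations should be noted. The drift is arbitrary in our results, but it does not contribute to the smoothing, whereas \cite{CHLT} allows it to enter the brackets. Also, the hypothesis of Theorem~\ref{thm:main}(i) is necessary when $H=1/2$ and $V_0=0$ (Proposition~\ref{prop:necessary}), but we do not claim that it is necessary for each individual equation when $H<1/2$.

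\smallskip

The proof of Theorem~\ref{thm:main} makes no use of Malliavin calculus. It has two ingredients.

\smallskip

\noindent\emph{(i)} For $H\le1/2$ we split off from $B$ a Brownian motion and a fast Ornstein--Uhlenbeck process. Given the remainder, the equation becomes Markovian in an enlarged space. Comparisons of this type are familiar from the study of mixed fractional Brownian motions \cite{Che}, and the link with Ornstein--Uhlenbeck processes goes back to \cite{CC}. The fast component is what produces the exponent $H$.

\smallskip

\noindent\emph{(ii)} We let the flow act on half-densities. This action is unitary, so the rough remainder disappears from the $L^2$ energy balance. We return to the action on functions by analytic continuation in the power of the Jacobian, in the manner of Stein's interpolation theorem.

\smallskip

Section~\ref{sec:prelim} contains the facts we need on flows and the splitting of $B$. The energy inequality is established in Section~\ref{sec:energy}. Section~\ref{sec:smooth} contains the proofs of the positive results, and Section~\ref{sec:examples} the examples behind Theorem~\ref{thm:sharp}.

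\smallskip

\noindent\textbf{Notation:} The letters $c,C$ denote positive constants whose value may vary. Sums over $j$ run from $1$ to $d$. Except in Section~\ref{sec:counter}, we assume $1/4<H\le1/2$.

\section{Rough flows and fractional Brownian motion}\label{sec:prelim}

We refer to \cite{FV} for rough path theory. Fix $p>1/H$ close to $1/H$, and denote by $\|\mathbf B\|_I$ the homogeneous $p$-variation norm of the lift of $B$ on an interval $I$. When $E$ is a compact manifold, the results quoted below apply after embedding $E$ in a Euclidean space and extending the vector fields.

\subsection{Action of the flow on Sobolev spaces}

Let $\Phi_{st}$ be the flow of \eqref{eq:rde} and let $J_{st}>0$ be its Jacobian determinant with respect to the volume of $E$. For $\zeta\in\mathbb C$ set
\[
\Gamma^\zeta_{st}f=J_{st}^{\frac12+i\zeta}\,f\circ\Phi_{st}.
\]
Then $\Gamma^\zeta_{su}=\Gamma^\zeta_{st}\Gamma^\zeta_{tu}$ for $s\le t\le u$. The operator $\Gamma^\zeta_{st}$ is unitary on $L^2(E)$ when $\zeta$ is real, and $\Gamma^{i/2}_{st}f=f\circ\Phi_{st}$.

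\begin{lemma}\label{lem:flow}
\emph{(i)} For each $l\in\Z$ there is a random variable $\Xi_l$ with finite moments of all orders such that $\|\Gamma^\zeta_{st}f\|_l\le \Xi_l\|f\|_l$ for all $f$, all $|\zeta|\le1$ and all $0\le s\le t\le T$.

\noindent\emph{(ii)} For each $\delta>0$ there are $c,C$ such that, for every interval $I\subset[0,T]$,
\[
\bp\Big(\sup_{y\in E}\ \sup_{s\le t\text{ in }I}\operatorname{dist}(\Phi_{st}(y),y)\ge\delta\Big)\le C\exp(-c|I|^{-2H}).
\]
\end{lemma}

\begin{proof}
If $t-s\le1$ and $\|\mathbf B\|_{[s,t]}\le1$, the derivatives of $\Phi_{st}$ and $\Phi_{st}^{-1}$ of any given order are bounded by a deterministic constant \cite[Chapter 11]{FV}. Hence $\Gamma^\zeta_{st}$ has norm at most some constant $C_l$ on $H^l$. For $l<0$ this follows by duality, the adjoint being an operator of the same form built from $\Phi_{st}^{-1}$. By \cite{CLL}, the interval $[0,T]$ can be cut into $N$ such intervals, where $\bp(N>n)\le C\exp(-cn^{1+c})$. Taking $C_l\ge1$ and $\Xi_l=C_l^N$ proves (i).

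The displacement in (ii) is at most $C(|I|+\|\mathbf B\|_I)$ when this quantity is small. Since $\|\mathbf B\|_I$ has the law of $|I|^H\|\mathbf B\|_{[0,1]}$, which has Gaussian tails \cite[Chapter 15]{FV}, we obtain (ii).
\end{proof}

\subsection{A splitting of the noise}\label{sec:split}

Let $I=[t_0,t_1]\subset[0,T]$ have length $\ep$, and let $\theta>0$. For a constant $\kappa>0$ set
\begin{equation}\label{eq:sigma}
\si_0^2=\kappa\,\ep^{2H-1},\qquad \si^2=\kappa\,\theta^{1-2H}.
\end{equation}
Let $W,W'$ be independent $d$-dimensional Brownian motions, and let $X$ be the stationary solution of $dX=-\theta X\,dt+\si\,dW'$. Its invariant law $\gamma$ has a density proportional to $\exp(-\theta|x|^2/\si^2)$. Define
\[
S_t=\int_0^t\mathbf 1_I(s)\,(\si_0\,dW_s+dX_s).
\]

\begin{lemma}\label{lem:split}
There is $\kappa>0$, depending only on $H$, with the following property. For all $I$ and $\theta$ there is a continuous centered Gaussian process $B'$ with independent components, independent of $(W,X)$, such that $B'+S$ is a fractional Brownian motion on $[0,T]$.
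\end{lemma}

\begin{proof}
We may take $d=1$. It suffices to show that $\be(\int\phi\,dS)^2\le\be(\int\phi\,dB)^2$ for every step function $\phi$ on $[0,T]$. The difference of the two covariances is then a covariance, and Kolmogorov's criterion gives continuity.

We have $\be(\int\phi\,dB)^2=c_H\int|\hat\phi|^2|\omega|^{1-2H}d\omega$. With $\psi=\phi\mathbf 1_I$,
\[
\be\Big(\int\phi\,dS\Big)^2=\frac{\kappa}{2\pi}\int|\hat\psi(\omega)|^2\Big(\ep^{2H-1}+\frac{\theta^{1-2H}\omega^2}{\omega^2+\theta^2}\Big)d\omega .
\]
Since $H\le1/2$, the second term in the parenthesis is at most $|\omega|^{1-2H}$. So is the first one when $|\omega|\ge1/\ep$. Moreover $|\hat\psi|^2\le\ep\int\psi^2$, so the frequencies $|\omega|<1/\ep$ carry at most a fraction $1/\pi$ of $\int|\hat\psi|^2$. The right hand side is therefore at most $C\kappa\int|\hat\psi|^2|\omega|^{1-2H}d\omega$.

Finally, multiplication by the indicator of an interval is bounded on the homogeneous space $\dot H^{1/2-H}(\R)$, uniformly in the interval. This is the boundedness of the Hilbert transform on $L^2(|\omega|^{1-2H}d\omega)$, valid because $|1-2H|<1$. The claim follows for small $\kappa$.
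\end{proof}

From now on $\kappa$ is fixed and we realize $B$ as $B'+S$. Outside $I$ the processes $B$ and $B'$ have the same increments. Hence $\Phi_{0t_0}$ and $\Phi_{t_1T}$ are measurable with respect to $B'$.

Let $b^n$ be the $n$-th dyadic piecewise linear interpolation of $B'$. Denote by $\Gamma^{\zeta,n}_{st}$ the operators attached to the Stratonovich equation driven by $b^n+S$.

\begin{lemma}\label{lem:approx}
If $\zeta\in\R$ and $F\in L^2(\Omega\times E)$, then $\Gamma^{\zeta,n}_{st}F\to\Gamma^\zeta_{st}F$ in $L^2(\Omega\times E)$.
\end{lemma}

\begin{proof}
The covariance of $B$ has finite $\varrho$-variation for $\varrho=1/(2H)<2$, and that of $S$ has finite $1$-variation. So the covariance of $B'$ has finite $\varrho$-variation. Linear interpolation increases this variation by at most a constant factor \cite[Section 15.2]{FV}. Hence the joint covariance of $(b^n+S,B)$ is bounded in $\varrho$-variation, while the variance of $b^n+S-B$ tends to $0$ uniformly.

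Under these two conditions the canonical lifts converge in probability in $p$-variation \cite[Theorem 15.37]{FV}. The canonical lift of $b^n+S$ is its Stratonovich lift, both being limits of piecewise linear approximations. The flows and their derivatives therefore converge in probability \cite[Chapter 11]{FV}. This gives $\Gamma^{\zeta,n}_{st}f\to\Gamma^\zeta_{st}f$ in $L^2(E)$, in probability, for $f\in C_c^\infty(E)$. All these operators are unitary, so the lemma follows by density and dominated convergence.
\end{proof}

\section{An energy inequality}\label{sec:energy}

We keep the notation of Section~\ref{sec:split}. For real $\zeta$, the operators
\[
D_j=V_j+\big(\tfrac12+i\zeta\big)\dv V_j,\qquad 0\le j\le d,
\]
are skew-symmetric on $L^2(E)$. The next result turns a coercivity estimate for these operators into decay for the rough flow. The operator $K$ measures the part of a function on which no coercivity is required.

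\begin{proposition}\label{prop:energy}
Let $\zeta\in\R$ and let $K$ be a bounded operator from $L^2(E)$ to a Hilbert space. Assume that for all $u\in H^1(E)$ and $\mu\in\R^d$,
\begin{equation}\label{eq:coercive}
(d+1)\|u\|^2\le\frac{\si_0^2}{\theta}\sum_j\|D_ju\|^2+\frac{\si^2}{\theta}\sum_j\|(D_j-i\mu_j)u\|^2+\|Ku\|^2 .
\end{equation}
Then every $B'$-measurable $F\in L^2(\Omega\times E)$ satisfies
\begin{equation}\label{eq:energy}
\be\big\|\be[\Gamma^\zeta_{t_0t_1}F\,|\,B']\big\|^2\le e^{-\theta\ep}\,\be\|F\|^2+\sup_{t\in I}\be\|K\Gamma^\zeta_{tt_1}F\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
In the first three steps we replace $B'$ by a deterministic piecewise linear path $b$, and we take a deterministic $F\in C_c^\infty(E)$. We write $\Gamma^b_{st}$ for the operators associated with $\zeta$ and the driver $b+S$.

\smallskip

\noindent\textit{Step 1: Energy balance.}
For $t\in I$, $y\in E$ and $x\in\R^d$, set
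\[
U_t(y,x)=\be\big[\Gamma^b_{tt_1}F(y)\,\big|\,X_t=x\big].
\]
By the classical moment estimates for stochastic flows \cite{Ku}, $U$ is smooth in $(y,x)$ and piecewise $C^1$ in $t$. Moreover every Sobolev norm in $y$ of every $x$-derivative of $U$ grows at most exponentially in $|x|$. This justifies the integrations by parts below.

Put $A_j=D_j+\partial_{x_j}$. Liouville's formula for the Jacobian and the Feynman--Kac formula give $U_{t_1}=F$ and
\[
-\partial_tU=\frac{\si_0^2}{2}\sum_jD_j^2U+\sum_j\Big(\frac{\si^2}{2}A_j^2-\theta x_jA_j\Big)U+\Big(D_0+\sum_j\dot b^j_tD_j\Big)U .
\]
Let $\|\cdot\|_\gamma$ be the norm of $L^2(dy\otimes\gamma)$. In this space $A_j^*=-A_j+2\theta\si^{-2}x_j$, so the middle term equals $-\frac{\si^2}{2}\sum_jA_j^*A_jU$. The last term is skew-symmetric. Hence
\begin{equation}\label{eq:balance}
\frac{d}{dt}\|U_t\|_\gamma^2=\si_0^2\sum_j\|D_jU_t\|_\gamma^2+\si^2\sum_j\|A_jU_t\|_\gamma^2 .
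\end{equation}
The path $b$ does not appear in this identity.

\smallskip

\noindent\textit{Step 2: Removing the Gaussian weight.}
Let $g>0$ be the square root of the density of $\gamma$, and put $\tilde U=gU_t$. Then $gA_jU_t=(A_j+\theta\si^{-2}x_j)\tilde U$. In the unweighted space $L^2(dy\,dx)$ we have $2\re\langle A_j\tilde U,x_j\tilde U\rangle=-\|\tilde U\|^2$, because $D_j$ is skew-symmetric and commutes with $x_j$. Expanding the square, we get
\[
\si^2\|A_jU_t\|_\gamma^2=\si^2\|A_j\tilde U\|^2+\theta^2\si^{-2}\|x_j\tilde U\|^2-\theta\|\tilde U\|^2\ge\si^2\|A_j\tilde U\|^2-\theta\|\tilde U\|^2 .
\]
Now take the Fourier transform of $\tilde U$ in $x$, with dual variable $\mu$. It turns $A_j$ into $D_j-i\mu_j$ and commutes with $D_j$ and $K$. Apply \eqref{eq:coercive} for each $\mu$ and integrate in $\mu$. Together with \eqref{eq:balance} this yields
\[
\frac{d}{dt}\|U_t\|_\gamma^2\ge\theta\|U_t\|_\gamma^2-\theta\|KU_t\|_\gamma^2 .
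\]

\smallskip

\noindent\textit{Step 3: Integration in time.}
Multiply by $e^{-\theta(t-t_0)}$ and integrate over $I$. Since $X_t$ has law $\gamma$, Jensen's inequality gives $\|\be\,\Gamma^b_{t_0t_1}F\|\le\|U_{t_0}\|_\gamma$ and $\|KU_t\|_\gamma^2\le\be\|K\Gamma^b_{tt_1}F\|^2$. We obtain
\begin{equation}\label{eq:energy-b}
\|\be\,\Gamma^b_{t_0t_1}F\|^2\le e^{-\theta\ep}\|F\|^2+\theta\int_Ie^{-\theta(t-t_0)}\,\be\|K\Gamma^b_{tt_1}F\|^2\,dt .
\end{equation}
By unitarity and density, this holds for all $F\in L^2(E)$.

\smallskip

\noindent\textit{Step 4: Conclusion.}
Since $B'$ is independent of $(W,X)$, we can apply \eqref{eq:energy-b} conditionally on $B'$, with $b=b^n$ and with the random function $F$ of the statement. Take expectations and let $n\to\infty$, using Lemma~\ref{lem:approx} and dominated convergence. The weight $\theta e^{-\theta(t-t_0)}$ has integral at most $1$, and \eqref{eq:energy} follows.
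\end{proof}

\section{Smoothness of the density}\label{sec:smooth}

\subsection{Proof of Theorem \ref{thm:main}}

We first put the absence of quasimodes in the form \eqref{eq:coercive}.

\begin{lemma}\label{lem:coercive}
Suppose that $O$ carries no $(\alpha,\beta)$-quasimode. Let $\chi\in C_c^\infty(O)$ with $0\le\chi\le1$, or let $\chi=1$ if $O=E$. Fix $c_0>0$ and $k\ge1$. Then for all large $\la$, and all $\zeta\in[-1,1]$, $\mu\in\R^d$ and $u\in H^1(E)$,
\begin{multline*}
(d+1)\|u\|^2\le\frac{c_0}{(\log\la)^{2\alpha}}\sum_j\|D_ju\|^2+\frac{c_0}{(\log\la)^{2\beta}}\sum_j\|(D_j-i\mu_j)u\|^2\\
+2(d+2)\big(\la^{2k}\|\chi u\|_{-k}^2+\|(1-\chi)u\|^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $A=4(d+2)/c_0$. We claim that for large $\la$, all $\mu$ and all $v\in C_c^\infty(O)$,
\begin{equation}\label{eq:claim}
A\|v\|^2\le\frac{\sum_j\|V_jv\|^2}{(\log\la)^{2\alpha}}+\frac{\sum_j\|(V_j-i\mu_j)v\|^2}{(\log\la)^{2\beta}}+A\la^{2k}\|v\|_{-k}^2 .
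\end{equation}
Otherwise \eqref{eq:claim} fails for some $\la_n\to\infty$, some $\mu_n$ and some $v_n$ with $\|v_n\|=1$. Then $\|v_n\|_{-1}\le\|v_n\|_{-k}^{1/k}\le1/\la_n$, so that $\ell_n\ge\log\la_n$. Moreover $\|V_jv_n\|=O(\ell_n^\alpha)$ and $\|(V_j-i\mu_{n,j})v_n\|=O(\ell_n^\beta)$, whence $|\mu_n|=O(\ell_n^\alpha)$. This is a quasimode, a contradiction.

By density we may assume $u\in C_c^\infty(E)$. Apply \eqref{eq:claim} to $v=\chi u$, and use the bounds
\[
\|(V_j-i\mu_j)(\chi u)\|^2\le2\|(D_j-i\mu_j)u\|^2+C\|u\|^2,\qquad \|u\|^2\le2\|\chi u\|^2+2\|(1-\chi)u\|^2 ,
\]
the first one also with $\mu=0$. After multiplication by $c_0/4$ we get the announced inequality, with $d+2-o(1)$ in place of $d+1$.
\end{proof}

We now prove both parts of the theorem together. Consider a family of test functions $f=f_R$, with $R$ large, such that
\begin{equation}\label{eq:test}
\|f\|_l\le C_lR^l\quad\text{for all }l\in\Z .
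\end{equation}
The constants below depend on the family only through the $C_l$ and the cutoff functions.

\smallskip

\noindent\textit{Step 1: Choice of the parameters.}
Let $M,k\ge1$ be large integers, and put $\la=R^{1/2}$ and $n=M\log\la$. In case (i) take
\[
I=[0,T],\qquad \ep=T,\qquad \chi=\chi_0=1 .
\]
In case (ii) take $\ep=n^{-1/(2H)}$, and let $I$ be either $[T-\ep,T]$ or $[0,\ep]$. Fix also $\chi_0,\chi\in C_c^\infty(O)$ with values in $[0,1]$, such that $\chi=1$ near the support of $\chi_0$.

In both cases set $\theta=n/\ep$, and split $B$ as in Lemma~\ref{lem:split}. By \eqref{eq:sigma},
\[
\frac{\si_0^2}{\theta}=\frac{\kappa\,\ep^{2H}}{n},\qquad\frac{\si^2}{\theta}=\frac{\kappa\,\ep^{2H}}{n^{2H}} .
\]
In case (i) these are constant multiples of $(\log\la)^{-1}$ and $(\log\la)^{-2H}$. In case (ii) they are constant multiples of $(\log\la)^{-2}$ and $(\log\la)^{-2H-1}$. Lemma~\ref{lem:coercive} thus shows that \eqref{eq:coercive} holds for large $R$ and all $\zeta\in[-1,1]$, with
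\[
Ku=\sqrt{2(d+2)}\,\big(\la^k\jD^{-k}(\chi u),\,(1-\chi)u\big)\in L^2(E)\oplus L^2(E).
\]

\smallskip

\noindent\textit{Step 2: Decay for real $\zeta$.}
The function $F=\chi_0\cdot f\circ\Phi_{t_1T}$ is $B'$-measurable. Set $G(\zeta)=\be[\Gamma^\zeta_{t_0t_1}F\,|\,B']$. Lemma~\ref{lem:flow}(i) and \eqref{eq:test} give
\begin{equation}\label{eq:apriori}
\be\|\Gamma^\zeta_{tt_1}F\|_l^4\le CR^{4l},\qquad l\in\Z,\quad|\zeta|\le1,\quad t\in I .
\end{equation}
In particular $\la^{2k}\,\be\|\chi\Gamma^\zeta_{tt_1}F\|_{-k}^2\le CR^{-k}$.

The function $(1-\chi)\Gamma^\zeta_{tt_1}F$ vanishes in case (i). In case (ii) it vanishes unless $\Phi_{tt_1}$ moves some point by at least the distance between $\operatorname{supp}\chi_0$ and $\{\chi\ne1\}$. By Lemma~\ref{lem:flow}(ii) and the Cauchy--Schwarz inequality, its mean square norm is at most $Ce^{-cn}$, with $c$ independent of $M$. Proposition~\ref{prop:energy} now gives
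\[
\be\|G(\zeta)\|^2\le C\big(e^{-n}+R^{-k}+e^{-cn}\big),\qquad\zeta\in[-1,1].
\]
Given $N$, we can therefore choose $M$ and $k$ so that $\|G(\zeta)\|_{L^2(\Omega\times E)}\le CR^{-N}$ on $[-1,1]$ for large $R$.

\smallskip

\noindent\textit{Step 3: Analytic continuation.}
The map $G$ is holomorphic in the unit disc, with values in $L^2(\Omega\times E)$, and it is bounded there uniformly in $R$ by \eqref{eq:apriori}. Let $\varpi>0$ be the harmonic measure of $[-1,1]$ seen from $i/2$ in the upper half disc. The two-constants theorem shows that
\[
v:=G(i/2)=\be[F\circ\Phi_{t_0t_1}\,|\,B']
\]
satisfies $\|v\|_{L^2(\Omega\times E)}\le CR^{-\varpi N}$. Since $\|v\|_l^2\le\|v\|\,\|v\|_{2l}$, another use of \eqref{eq:apriori} yields
\begin{equation}\label{eq:decay}
\be\|v\|_l^2\le CR^{2l-\varpi N},\qquad l\ge0 .
\end{equation}

\smallskip

\noindent\textit{Step 4: Conclusion in case (i).}
Write $P_Tf(a)=\be f(y_T)$, so that $P_Tf=\be v$. Every $f$ with $\|f\|=1$ and with spectral support in $\{R\le\jD<2R\}$ satisfies \eqref{eq:test}. For such $f$, \eqref{eq:decay} shows that $\|P_Tf\|_l$ decays faster than any power of $R$. Sum over dyadic values of $R$, and use Lemma~\ref{lem:flow}(i) for the low frequencies. We find that $P_T$ is bounded from $H^{-l}$ to $H^l$ for every $l$. Its kernel $q_T$ is therefore smooth on $E\times E$.

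\smallskip

\noindent\textit{Step 5: Conclusion in case (ii).}
Let $\psi$ be a smooth function with compact support in a chart. Take $f=\psi\,e^{i\xi\cdot y}$ and $R=|\xi|$, so that \eqref{eq:test} holds. Since $y_{t_0}$ is $B'$-measurable, we have $\be F(y_{t_1})=\be\,v(y_{t_0})$. By \eqref{eq:decay} and the Sobolev embedding,
\[
|\be F(y_{t_1})|\le C\,\be\|v\|_m\le CR^{m-\varpi N/2},\qquad m=\dim E .
\]
If $\psi$ is supported in $O$, choose $I=[T-\ep,T]$ and $\chi_0=1$ on $\operatorname{supp}\psi$. Then $F(y_{t_1})=f(y_T)$. If $a\in O$ and $\psi$ is arbitrary, choose $I=[0,\ep]$ and $\chi_0=1$ near $a$. Then $F(y_{t_1})=f(y_T)$ outside an event of probability at most $Ce^{-cn}$, by Lemma~\ref{lem:flow}(ii).

As $N$ and $M$ can be taken arbitrarily large, in both situations $\be[\psi(y_T)e^{i\xi\cdot y_T}]$ decays faster than any power of $|\xi|$. This finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:comparison}}

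A $(1/2,H)$-quasimode is also a $(1/2,1/2)$-quasimode. So it suffices to combine Theorem~\ref{thm:main}(i) with the next proposition. The necessity of logarithmic estimates is in the spirit of \cite{Mo}, and the proof uses the Dirichlet quotient method of \cite{BT}.

\begin{proposition}\label{prop:necessary}
If $e^{tL}$ maps $L^2(E)$ into $H^1(E)$ for all $t>0$, then $E$ carries no $(1/2,1/2)$-quasimode.
\end{proposition}

\begin{proof}
By the closed graph theorem and duality, $\|e^{tL^*}u\|\le C_t\|u\|_{-1}$. Write $L^*=-A+Q$ with $A=\frac12\sum_jV_j^*V_j$. Since $V_j^*=-V_j-\dv V_j$, we have $\|Qu\|^2\le C(\langle Au,u\rangle+\|u\|^2)$.

Let $u\in C_c^\infty(E)$ with $\|u\|=1$, and put $u(t)=e^{tL^*}u$ and $\Lambda(t)=\langle Au(t),u(t)\rangle/\|u(t)\|^2$. As long as $u(t)\neq0$,
\[
\Lambda'=\frac{-2\|(A-\Lambda)u(t)\|^2+2\re\langle(A-\Lambda)u(t),Qu(t)\rangle}{\|u(t)\|^2}\le\frac{\|Qu(t)\|^2}{2\|u(t)\|^2}\le C(\Lambda+1),
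\]
and $(\log\|u(t)\|)'\ge-C(\Lambda+1)$. It follows that $\|u(t)\|\ge\exp(-Ct(\Lambda(0)+1))$ for $t\le1$.

For the elements $u_n$ of a $(1/2,1/2)$-quasimode we have $\Lambda(0)=O(\ell_n)$. We would thus get $e^{-C't\ell_n}\le C_te^{-\ell_n}$ for all large $n$, with $C'$ independent of $t\le1$. This is impossible when $t<1/C'$.
\end{proof}

\subsection{Checking the absence of quasimodes}

Quasimodes can be localized. Let $(\chi_l)$ be a finite smooth partition of unity on a compact set which contains the supports of a quasimode. Then, for some $l$ and along a subsequence, $\|\chi_lu_n\|$ is bounded below, and $(\chi_lu_n/\|\chi_lu_n\|,\mu_n)$ is again a quasimode. Corollary~\ref{cor:flat} therefore follows from Theorem~\ref{thm:main} and the next result. In the proofs of this subsection we drop the index $n$.

\begin{proposition}\label{prop:flat}
If $y_*$ is $\beta$-admissible and $\alpha\ge\beta$, then some neighborhood of $y_*$ carries no $(\alpha,\beta)$-quasimode.
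\end{proposition}

\begin{proof}
We work in a small chart and use Kohn's commutator estimate \cite{Ko}, which holds for arbitrary smooth vector fields. It states that, with $s=2^{1-r}$ and for $u$ supported in a fixed compact set,
\begin{equation}\label{eq:kohn}
\|V_{[w]}u\|_{s-1}\le C\Big(\sum_j\|V_ju\|+\|u\|\Big),\qquad|w|\le r .
\end{equation}
Let $(u,\mu)$ be a quasimode supported near $y_*$. The right hand side of \eqref{eq:kohn} is then $O(\ell^\alpha)$. If $\hh_r(y_*)>0$, we get $\|u\|_s=O(\ell^\alpha)$. By interpolation this contradicts $\|u\|=1$ and $\|u\|_{-1}=e^{-\ell}$.

In the other case, say that $V_1\vp(y_*)\neq0$. Choose coordinates in which $V_1=\partial_1$ and $\{\vp=0\}=\{y^1=0\}$, so that $|\vp|$ is comparable to $|y^1|$. Fix $\eta>0$ and let $\rho=\eta\ell^{-\beta}$. Let $\chi$ be a smooth function of $y^1/\rho$ with values in $[0,1]$, equal to $0$ for $|y^1|\le\rho/2$ and to $1$ for $|y^1|\ge\rho$.

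Admissibility gives $\hh_r\ge e^{-o(\ell)}$ on the support of $\chi$. Inverting the matrix $\sum_wV_{[w]}V_{[w]}^{\mathsf T}$, we can write $\chi\partial_l=\sum_wc_{lw}V_{[w]}$ with $\|c_{lw}\|_{C^1}\le e^{o(\ell)}$. Multiplication by a $C^1$ function is bounded on the Sobolev spaces of order between $-1$ and $1$. So \eqref{eq:kohn} gives
\[
\|\chi u\|_s\le e^{o(\ell)},\qquad\text{while}\qquad\|\chi u\|_{-1}\le e^{-\ell+o(\ell)} .
\]
By interpolation, $\|\chi u\|\to0$.

Next, the function $\tilde u=e^{-i\mu_1y^1}u$ satisfies $\|\partial_1\tilde u\|\le C\ell^\beta$. Comparing it with its translate by $2\rho$ in the direction $y^1$, we obtain
\[
\|u\|_{L^2(|y^1|\le\rho)}\le\|\chi u\|+2\rho\|\partial_1\tilde u\|\le o(1)+2C\eta .
\]
Hence $1=\|u\|\le o(1)+2C\eta$, which is false for small $\eta$.
\end{proof}

Finally, we show that the parameter $\mu$ can be removed when the vector fields are independent. The condition $\alpha\le2\beta$ below holds in both parts of Theorem~\ref{thm:main}, because $H>1/4$.

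\begin{proposition}\label{prop:indep}
Let $O$ be relatively compact, and let $V_1,\ldots,V_d$ be linearly independent at each point of $\overline O$. If $\beta\le\alpha\le2\beta$ and $O$ carries an $(\alpha,\beta)$-quasimode, then it carries a $(\beta,\beta)$-quasimode.
\end{proposition}

\begin{proof}
We may assume that the quasimode is supported in a chart. Let $\sum_l\chi_l^2=1$, where the $\chi_l$ are translates of a bump function at scale $\rho=\ell^{-\beta}$. Only $O(\rho^{-m})$ of them meet the support of $u$, and
\[
\sum_l\sum_j\|(V_j-i\mu_j)(\chi_lu)\|^2\le C\ell^{2\beta},\qquad\sum_l\|\chi_lu\|_{-1}^2\le C\rho^{-m-2}e^{-2\ell}\le Ce^{-\ell}.
\]
Since $\sum_l\|\chi_lu\|^2=1$, there is an index $l$ for which $v=\chi_lu/\|\chi_lu\|$ satisfies $\|(V_j-i\mu_j)v\|\le C\ell^\beta$ for all $j$, and $\|v\|_{-1}\le Ce^{-\ell/2}$.

By independence there is a real linear function $\psi$, with $|\nabla\psi|\le C|\mu|$, such that $V_j\psi=\mu_j$ for all $j$ at one point of $\operatorname{supp}v$. On this support we then have $|V_j\psi-\mu_j|\le C|\mu|\rho\le C\ell^{\alpha-\beta}\le C\ell^\beta$. Therefore $\|V_j(e^{-i\psi}v)\|\le C\ell^\beta$ and $\|e^{-i\psi}v\|_{-1}\le C\ell^\alpha e^{-\ell/2}$. The functions $e^{-i\psi}v$, with $\mu=0$, form the required quasimode.
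\end{proof}

\section{Optimality of the results}\label{sec:examples}

\subsection{The two thresholds}

The following example is modeled on those of \cite{KS}. On $E=(\R/2\pi\Z)^4$ take $V_0=0$ and
\[
V_1=\partial_1,\qquad V_2=\partial_2+A(y^1)G(y^3)\,\partial_4,\qquad V_3=\partial_3,\qquad A(x)=\exp(-|\sin x|^{-\nu}),
\]
where $\nu>0$ and $G$ is smooth. These vector fields are pointwise independent.

On an open set where $G=1$, the brackets include the fields $A^{(k)}(y^1)\partial_4$ for $k\ge1$. Away from $\pi\Z$ the function $A$ is analytic and nonconstant, so the brackets span. Near $\pi\Z$ we have $\hh_2\ge c\exp(-3|\sin y^1|^{-\nu})$. All points of such an open set are thus $\beta$-admissible when $\nu<1/\beta$. In view of Proposition~\ref{prop:flat}, Theorem~\ref{thm:sharp}(i) is a consequence of the next statement.

\begin{proposition}
\emph{(i)} Let $G=1$. Then $y_T$ has a smooth density for all $a$ and all $T>0$ if and only if $\nu<1/H$.

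\noindent\emph{(ii)} Let $G=1$ on $[-1,1]$ and $G=0$ on $[\pi-1,\pi+1]$, and put $O=\{|y^3|<1\}$. If $\nu<2/(1+2H)$, then $y_T$ has a smooth density in $O$. If $\nu>2/(1+2H)$ and $a=(0,0,\pi,0)$, then it has no locally bounded density in $O$.
\end{proposition}

\begin{proof}
The positive assertions follow from Corollary~\ref{cor:flat}. For the negative ones take $a=0$ in case (i). In both cases
\[
y^4_T=\int_0^TA(B^1_t)\,G(y^3_t)\,dB^2_t .
\]
We use three classical facts, all of which can be found in \cite{LS}. The first is the small ball estimate $\bp(\sup_{[0,\ep]}|B^1|\le\rho)\ge\exp(-C\ep\rho^{-1/H})$ for $\rho\le\ep^H$. The second is the Khatri--\v Sid\'ak inequality, by which a symmetric slab and a symmetric convex set are positively correlated. The third is the bound $\bp(B^3+h\in\mathcal C)\ge e^{-\|h\|^2/2}\,\bp(B^3\in\mathcal C)$ for symmetric sets $\mathcal C$, where $\|h\|$ is the Cameron--Martin norm.

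Let $\rho$ be small. In case (i) put $\ep=T$, and let $\mathcal A$ be the event that $|B^1|\le2\rho$ on $[0,T]$. Then $\bp(\mathcal A)\ge\exp(-CT\rho^{-1/H})$, with $C$ independent of $T$.

In case (ii) put $\ep=\rho^{1/(H(1+2H))}$. Let $h$ vanish on $[0,T-\ep]$ and be a rescaled smooth step from $0$ to $\pi$ on $[T-\ep,T]$. By scaling, $\|h\|\le C\ep^{-H}$. Let $\mathcal A$ be the event that $|B^1|\le2\rho$ on $[T-\ep,T]$ and $|B^3+h|\le1/2$ on $[0,T]$. Then
\[
\bp(\mathcal A)\ge c\rho\exp\big(-C\ep\rho^{-1/H}-C\ep^{-2H}\big)\ge\exp\big(-C\rho^{-2/(1+2H)}\big).
\]
On this event $|y^3_T|\le1/2$, and the integral defining $y_T^4$ gets no contribution from $[0,T-\ep]$.

In both cases, intersect $\mathcal A$ with $\{\|\mathbf B\|_{[0,T]}\le\rho^{-1/H}\}$. This removes a probability at most $C\exp(-c\rho^{-2/H})$, which is negligible. On the resulting event we may replace $A$ by a smooth truncation which agrees with it on $[-3\rho,3\rho]$ and is supported in $[-4\rho,4\rho]$. Its $C^4$ norm is at most $\rho^{-C}\exp(-(4\rho)^{-\nu})$. The rough integral of a one-form is bounded by this norm times a polynomial in $\|\mathbf B\|_{[0,T]}$ \cite[Chapter 10]{FV}. Hence $|y^4_T|\le\delta:=\exp(-(5\rho)^{-\nu})$ for small $\rho$.

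A density which is bounded, on $E$ in case (i) or on $\{|y^3|\le1/2\}$ in case (ii), would force $\bp(\mathcal A)\le C\delta$. In case (i) this fails as $\rho\to0$ if $\nu>1/H$, and also if $\nu=1/H$ and $T$ is small. In case (ii) it fails if $\nu>2/(1+2H)$.
\end{proof}

\subsection{Failure for $H>1/2$}\label{sec:counter}

We now prove Theorem~\ref{thm:sharp}(ii). The idea is that planar Brownian motion hits small discs with logarithmic probability, while for $H>1/2$ this probability is polynomially small.

Use coordinates $(x,z)\in(\R/\Z)^2\times\R/\Z$. Let $\psi\ge0$ be smooth on $\R^2$, equal to $1$ on the unit disc and supported in the disc of radius $2$. For a large integer $K\ge3$ put $\rho_k=2^{-k}$ and $w_k=2^{-Kk}$, and define
\[
A(x)=\sum_{k\ge1}w_k^k\sum_{q\in\rho_k\Z^2}\psi\Big(\frac{x-q}{w_k}\Big),\qquad V_1=\partial_{x_1},\quad V_2=\partial_{x_2},\quad V_3=A(x)\,\partial_z ,
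\]
with $V_0=0$. The $k$-th term of $A$ has $C^l$ norm at most $C_lw_k^{k-l}$, so $A$ is smooth.

\smallskip

\noindent\textit{Step 1: There is no quasimode.}
An $(\alpha,\beta)$-quasimode would give functions $u$ with $\|u\|=1$, $\|u\|_{-1}=e^{-\ell}$ and $\|V_ju\|\le C\ell^\alpha$, where $\ell\to\infty$. Expand $u=\sum_{n\in\Z}v_n(x)e^{2\pi inz}$. The part $u'$ of this sum with $|n|\le e^{\ell/2}$ satisfies
\[
\|u'\|^2\le\|u'\|_1\|u'\|_{-1}\le Ce^{-\ell/2}.
\]
For the remaining part, let $k$ be the largest integer with $w_k^{k+1}\ge e^{-\ell/2}$. It is of order $\sqrt\ell$. Let $Q$ be a square of side $\rho_k$ centered at a point of $\rho_k\Z^2$, and let $Q'$ be the concentric disc of radius $w_k$. Poincar\'e's inequality, applied on $Q$ and on the dyadic discs between $Q'$ and $Q$, gives
\[
\int_Q|v|^2\le C\rho_k^2\log^2(\rho_k/w_k)\int_Q|\nabla v|^2+C\rho_k^2w_k^{-2}\int_{Q'}|v|^2 .
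\]
If $|n|>e^{\ell/2}$, then $|n|A\ge1/w_k$ on $Q'$. Summing over the squares and over these values of $n$, we get
\[
\|u-u'\|^2\le Ck^24^{-k}\sum_j\|V_ju\|^2\le Ck^24^{-k}\ell^{2\alpha}\longrightarrow0 .
\]
This contradicts $\|u\|=1$. In particular, Theorem~\ref{thm:main}(i) with $H=1/2$ shows that the assumption of Theorem~\ref{thm:comparison} is satisfied.

\smallskip

\noindent\textit{Step 2: There is no density.}
Let $H>1/2$ and $w\le1$. Cut $[0,T]$ into at most $Cw^{-1/H}$ intervals of length at most $w^{1/H}$. On each of them, the $2w$-neighborhood of the path of $(B^1,B^2)$ has expected area at most $Cw^2$. The $2w$-neighborhood of the whole path thus has expected area at most $Cw^{2-1/H}$.

Consider the set of points $x$ such that $x+(B^1_t,B^2_t)$ meets $\{A\ne0\}$ at some time $t\le T$. Its expected measure is at most
\[
C\sum_{k\ge1}4^k\,2^{-Kk(2-1/H)} .
\]
Since $2-1/H>0$, this is less than $1$ for large $K$. So for some starting point $a=(x,z)$, the function $A$ vanishes along the whole trajectory with positive probability. On this event the last coordinate of $y_T$ equals $z$. The law of $y_T$ therefore charges a hypersurface, which proves Theorem~\ref{thm:sharp}(ii). \qed

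\end{document}
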